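\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Se}{S_{\rm e}}
\newcommand{\TM}{\mathfrak{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{\mathsf{T}}
\def\QED{\hfill$\Box$}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}
\sloppy

\title{Exact Variable-Length Resolvability \\ for Three Terminals Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study \emph{exact distributed} resolvability: several terminals receive the same variable-length uniform random number and, with the help of private randomness, must reproduce a memoryless target source without error. The least average length rate is known as the exact common information. It has a single-letter formula for two terminals, and its approximate counterpart has one for any number of terminals. We prove that for three terminals it is uncomputable. No algorithm that is given a rational distribution on a product of three finite alphabets can approximate the rate to within any prescribed additive constant. In particular, the two-terminal formula does not extend, and no computable finite-letter formula can replace it. The proof encodes the entangled value of a nonlocal game in a Gaussian transport--entropy inequality, and then turns this inequality into the converse theorem for a finite-alphabet source.
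\end{abstract}

\section{Introduction}

A basic question in random number generation is how much uniform randomness is needed to produce a given target distribution. Han and Verd\'u \cite{HV} called the answer \emph{resolvability} and determined it for fixed-length random numbers and asymptotically vanishing error. Yagi and Han \cite{YH} allowed the uniform random number to have variable length. They obtained general formulas, in which an input entropy is minimized over a neighborhood of the target at each block length, and asked whether such formulas reduce to single-letter ones in the memoryless case. A positive answer for discrete memoryless channels under the variational distance appears in \cite{YH2}.

Variable length also makes it possible to generate the target \emph{exactly} \cite{KY}. For one terminal this costs nothing in rate. The situation is different when the target has several components, each produced by a separate terminal, and only the randomness common to the terminals is charged. With vanishing error, the optimal rate is Wyner's common information \cite{Wyner}, which has a single-letter formula for any number of terminals \cite{LXC}. With no error, it is the \emph{exact common information}, considered by Witsenhausen \cite{Wits}, formulated operationally by Kumar, Li, and El Gamal \cite{KLE}, and studied for more than two terminals by Li and El Gamal \cite{LE}. For two terminals, Yu and Tan \cite{YT} showed that it can exceed Wyner's quantity and gave a multi-letter formula. Yu \cite{Yu} recently proved that this formula is additive, which settles the two-terminal problem. Does the exact rate, like the approximate one, have a single-letter formula for any number of terminals?

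In this paper we show that for three terminals it has no computable characterization of any kind. From a Turing machine we construct a finite-alphabet memoryless source whose exact resolvability reveals whether the machine halts, with an arbitrarily large additive gap. The model contains a single random number and a single rate, and the terminals neither observe a source nor communicate.

Undecidability is known for other problems of information theory, such as the solvability of network coding instances \cite{Li}. For common information, the hardness results known to us concern NP-hardness of computable quantities \cite{BV}. Our reduction starts from the theorem $\mathsf{MIP}^*=\mathsf{RE}$ of Ji, Natarajan, Vidick, Wright, and Yuen \cite{MIP}, whose consequences for optimization over matrices of unbounded size are well known \cite{MNY}. The link with our classical problem is that a Gaussian code of block length $n$ is described by $n\times n$ covariance matrices, which need not commute. The block length plays the role of the dimension of a quantum strategy.

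Sec.\ \ref{sec:review} reviews the known formulas, and Sec.\ \ref{sec:main} states the main theorem. The proof has three stages. In Sec.\ \ref{sec:det} we encode a nonlocal game in the maximization of a determinant. In Sec.\ \ref{sec:test} we convert this into an inequality between entropy and optimal transport on finite alphabets, using the Gaussian saturation theorem of \cite{NT,CW}. In Sec.\ \ref{sec:source} we build a source for which that inequality decides whether a simple code is optimal.

\section{Distributed Resolvability: Review}\label{sec:review}

Let $\pi$ be a distribution on a product $\mathcal X_1\times\dots\times\mathcal X_k$ of finite alphabets, and let $\pi^n$ be its memoryless extension. Logarithms are natural. A \emph{code} of length $n$ consists of a discrete \emph{seed} $W$ and, for each value $w$, a tuple $p_w=(p_{w,1},\dots,p_{w,k})$ of distributions on $\mathcal X_1^n,\dots,\mathcal X_k^n$. Given $W=w$, terminal $j$ privately draws its output from $p_{w,j}$. For a tuple $p$ we write $\bar p=p_1\times\dots\times p_k$, so that the output distribution is $\E[\bar p_W]$. We call the code a \emph{decomposition} of its output distribution.

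\begin{theorem}[Wyner \cite{Wyner}; Liu, Xu, and Chen \cite{LXC}]\label{th:wyner}
The least rate of a fixed-length uniform seed for which the normalized divergence between the output distribution and $\pi^n$ can be made to vanish is
\begin{align}
C_{\rm W}(\pi)=\min I(X_1,\dots,X_k;W),
\end{align}
where the minimum is over the decompositions of $\pi$. \QED
\end{theorem}

For a tuple $p$ with $\bar p\ll\pi$, let
\begin{align}
J(p|\pi)=-\sum_{j}H(p_j)+\max_Q\E_Q\Big[\log\frac1\pi\Big],
\end{align}
where, here and below, $Q$ ranges over the couplings of $p_1,\dots,p_k$. Taking infima over the decompositions of $\pi$, define
\begin{align}
G(\pi)=\inf H(W),\qquad \Gamma(\pi)=\inf\E[J(p_W|\pi)].
\end{align}
By Carath\'eodory's theorem, seeds with at most $1+\prod_j|\mathcal X_j|$ values suffice for $\Gamma$. The exact common information is $\lim_n G(\pi^n)/n$.

\begin{theorem}[Yu and Tan \cite{YT}; Yu \cite{Yu}]\label{th:yu}
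For $k=2$ and every $\pi$,
\begin{align}
\lim_{n\to\infty}\frac1nG(\pi^n)=\Gamma(\pi).
\end{align}
\QED
\end{theorem}

These two theorems are stated for comparison and are not used in our proofs.

\section{Exact Variable-Length Resolvability}\label{sec:main}

\subsection{Definitions}

Let $\mathcal U$ be an alphabet of size $K\ge2$. As in \cite{YH}, a \emph{variable-length uniform random number} $U^{(L_n)}$ has a random length $L_n$ with an arbitrary distribution, and is uniform on $\mathcal U^\ell$ given $L_n=\ell$.

\begin{definition}[Exact Resolvability]
A rate $R$ is \emph{exactly achievable} for $\pi$ if for every $n$ there is a decomposition of $\pi^n$ whose seed is a variable-length uniform random number $U^{(L_n)}$, and
\begin{align}
\limsup_{n\to\infty}\frac{\log K}{n}\,\E[L_n]\le R.
\end{align}
The infimum $\Se(\pi)$ of these rates is the \emph{exact resolvability} of $\pi$. \QED
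\end{definition}

\subsection{General Formula and Its Uncomputability}

The following formula is obtained by the method that \cite{KLE,YT} use for two terminals.

\begin{proposition}\label{pr:general}
For every $k$ and $\pi$,
\begin{align}
\Se(\pi)=\lim_{n\to\infty}\frac1nG(\pi^n)=\inf_n\frac1n\Gamma(\pi^n).\label{eq:general}
\end{align}
In particular, $\Se(\pi^m)=m\Se(\pi)$.
\end{proposition}
(\emph{Proof})~~See Appendix \ref{app:general}. \QED

\medskip
Our main theorem shows that for $k=3$ the limit in \eqref{eq:general} cannot be evaluated.

\begin{theorem}\label{th:main}
There is an algorithm which, given a Turing machine $\TM$ and a positive integer $B$, outputs a rational distribution $\pi$ on a product of three finite alphabets and a rational number $R$ such that
\begin{align}
\Se(\pi)&\le R &&\text{if $\TM$ halts,}\\
\Se(\pi)&\ge R+B &&\text{if $\TM$ does not halt.}
\end{align}
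Hence, for every $k\ge3$, no algorithm approximates the exact resolvability of all rational $k$-terminal sources to within a fixed additive constant. \QED
\end{theorem}

The case $k>3$ follows by adding terminals with constant outputs. The proof occupies Secs.\ \ref{sec:det}--\ref{sec:source}.

\begin{remark}\label{re:letter}
Consider any formula built from finitely many minimizations and maximizations over auxiliary distributions on alphabets of computably bounded size. Suppose that its constraints are polynomial, as marginal and Markov conditions are, and that its objective is a computable linear combination of entropies and probabilities. Such a formula can be evaluated to any accuracy: approximate $x\log x$ uniformly by a polynomial and apply Tarski's decision procedure. By Theorem \ref{th:main}, no such formula stays within a constant of $\Se$ for three terminals. \QED
\end{remark}

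Since $\Gamma(\pi^n)$ is a formula of this kind, we obtain the following contrast with Theorem \ref{th:yu}.

\begin{corollary}
For three terminals, $\Gamma$ is not additive. Moreover, for every computable choice of a block length $n=n(\pi)$, the difference $\Gamma(\pi^n)/n-\Se(\pi)$ is unbounded over rational $\pi$. \QED
\end{corollary}

\begin{remark}
The same conclusions hold for \emph{fixed-length} uniform seeds when the output distribution is required to be at most $(1+o(1))\pi^n$ pointwise, that is, under the R\'enyi divergence of order $\infty$. As in \cite{YT}, the optimal rate of that problem equals $\Se(\pi)$; see the end of Appendix \ref{app:general}. \QED
\end{remark}

Throughout the proof, $C$ denotes a positive constant that may change from line to line. It can be computed from the objects fixed up to that point and never depends on the block length. Every choice of a ``sufficiently small'' or ``sufficiently large'' parameter is effective and does not require knowing whether $\TM$ halts.

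\section{A Determinant Problem with Three Blocks}\label{sec:det}

\subsection{Definitions}

Let $E=\C^d$, regarded as a real Euclidean space of dimension $2d$. We write $\langle\cdot,\cdot\rangle$ for the real inner product, $^*$ for the real adjoint, $\|\cdot\|$ for the Frobenius norm, and $\|\cdot\|_\op$ for the operator norm. An operator or quadratic form on $E$ or $E^3$ is extended to $E\otimes\R^n$ or $E^3\otimes\R^n$ by tensoring with $I_n$, without change of notation.

\begin{definition}
Let $\Omega$ be a symmetric operator on $E^3$ whose three diagonal blocks are $\preceq\frac34I$. A symmetric block-diagonal operator $Z=Z_1\oplus Z_2\oplus Z_3$ on $E^3\otimes\R^n$ is \emph{feasible at length $n$} if $Z\preceq\Omega$. Its \emph{value} is
\begin{align}
\Psi(Z)=-\log\det(I-Z).
\end{align}
\QED
\end{definition}

Every feasible $Z$ satisfies $Z\preceq\frac34I$, so its value is finite.

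\subsection{Reduction from Nonlocal Games}

Suppose that $\{1,\dots,d\}$ is partitioned into $q$ classes. A \emph{measurement family} of size $n$ is a list of real positive semidefinite $n\times n$ matrices $X_1,\dots,X_d$ that sum to $I$ over each class.

\begin{theorem}[Ji, Natarajan, Vidick, Wright, and Yuen \cite{MIP}]\label{th:mip}
From $\TM$ one can compute such a partition and a symmetric rational matrix $(g_{ll'})$ with entries in $[0,1]$ for which
\begin{align}
\operatorname{val}(X)=\frac1n\sum_{l,l'}g_{ll'}\tr(X_lX_{l'})
\end{align}
has the following properties. If $\TM$ halts, some measurement family consisting of projections has $\operatorname{val}(X)=1$. Otherwise, every measurement family of every size has $\operatorname{val}(X)\le\frac12$. \QED
\end{theorem}

In the language of \cite{MIP}, an index $l$ is a question--answer pair, a class is a question, and $g$ is the symmetrized product of the question distribution and the winning predicate. Then $\operatorname{val}(X)$ is a winning probability on a maximally entangled state.\footnote{In the halting case, \cite{MIP} gives a perfect strategy that is projective and consistent. Its projections commute with the reduced state, and restricting them to an eigenspace of that state with positive eigenvalue gives the form used here. Complex matrices are made real by doubling their size.}

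For a real quadratic form $f$ on $\C^d$, call a tuple $A=(A_1,\dots,A_d)$ of complex symmetric $n\times n$ matrices \emph{admissible} if
\begin{align}
\re\sum_l\zeta_l^\T A_l\zeta_l\le f(\zeta)\qquad(\forall\zeta\in(\C^n)^d).\label{eq:adm}
\end{align}

\begin{lemma}\label{le:game}
From $\TM$ one can compute a basis $v_1,\dots,v_d$ of $\R^d$, a positive definite $f$, and numbers $\beta>0$ and $0<u_0<u_1$ with the following properties, where $N(A)=\|\sum_lv_lv_l^\T\otimes A_l\|^2$.
\begin{enumerate}
\item Every admissible $A$ has $\|A_l\|_\op\le3$ for all $l$.
\item If $\TM$ does not halt, every admissible $A$ has $N(A)\le u_0n$.
\item If $\TM$ halts, then for some $n$ there is an $A$ with $N(A)\ge u_1n$ that satisfies \eqref{eq:adm} with $f(\zeta)-\beta|\zeta|^2$ on the right.
\end{enumerate}
\end{lemma}
(\emph{Proof})~~See Appendix \ref{app:game}. \QED

\begin{theorem}\label{th:det}
From $\TM$ one can compute an operator $\Omega$ as above and numbers $b_0<b_1$ with the following properties. If $\TM$ does not halt, then $\Psi(Z)\le b_0n$ for every $n$ and every $Z$ feasible at length $n$. If $\TM$ halts, then for some $n$ there is a feasible $Z$ with $\|Z\|_\op\le\frac12$ and $\Psi(Z)\ge b_1n$. \QED
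\end{theorem}

\begin{remark}
The operator will be $\Omega=a\Pi+\kappa\Omega_0$, with $\Pi$ a projection and $\kappa$ small. The game enters the optimal value with the coefficient $\frac12-\frac1a$, so we need $a>2$. The diagonal blocks of $a\Pi$ are close to $\frac a3I$ and must stay below $I$, so we need $a<3$. With two terminals the second condition would be $a<2$. This is where the third terminal is used. \QED
\end{remark}

\medskip\noindent
\emph{Proof of Theorem \ref{th:det}}

\smallskip\noindent\emph{Construction of $\Omega$:}

Put $a=\frac{21}{10}$ and $\theta=\frac12-\frac1a>0$. Let $t_1,\dots,t_d$ be complex numbers close to $\omega=(-1+i\sqrt3)/2$, and put
\[
(t_{1l},t_{2l},t_{3l})=(1,\;t_l,\;-1-t_l).
\]
Define complex-linear maps $T_j$ on $E$ by $T_jv_l=\overline{t_{jl}}\,v_l$, so that $T_1=I$ and $T_1+T_2+T_3=0$. Let $\Pi$ be the orthogonal projection of $E^3$ onto $\{(T_1y,T_2y,T_3y):y\in E\}$. Let $\iota y=(y,y,y)$; then $\Pi\iota=0$.

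For $x=(x^1,x^2,x^3)\in E^3\otimes\R^n$, write $z_l^j=v_l^\T x^j\in\C^n$. Then $\Pi x=0$ if and only if $\sum_jt_{jl}z_l^j=0$ for every $l$. To a tuple $A$ of complex symmetric matrices we attach the block-diagonal operator $Z[A]$ defined by
\begin{align}
\langle x,Z[A]x\rangle=\re\sum_{j,l}t_{jl}\,(z_l^j)^\T A_lz_l^j.
\end{align}
Its $j$th block maps $x^j$ to $\sum_lv_l\otimes\overline{t_{jl}A_lz_l^j}$. Thus $Z[A]_j=T_jZ[A]_1$ and $\tr Z[A]=0$. Expanding around $z_l^3$ gives
\begin{align}
\langle x,Z[A]x\rangle=\re\sum_l\zeta_l^\T A_l\zeta_l\quad(x\in\ker\Pi),\qquad
\zeta_l(x):=\sqrt{t_l(1+t_l)}\,(z_l^2-z_l^3).\label{eq:kernel}
\end{align}
The map $x\mapsto\zeta(x)$ on $\ker\Pi$ is onto, and its kernel is the range of $\iota$. We define
\begin{align}
\Omega=a\Pi+\kappa\Omega_0,\qquad \langle x,\Omega_0x\rangle=f\big(\zeta((I-\Pi)x)\big).
\end{align}
Note that $\Omega\iota=0$.

To choose the $t_l$, consider first the case in which they all equal $\omega$. Then $\|Z[A]\|^2=6N(A)$ and the $T_j$ are orthogonal. After the $j$th copy of $E$ is rotated by $T_j^*$, the projection, which we call $\Pi_0$, has all nine blocks equal to $\frac13I$. The linear map that sends a symmetric block-diagonal $Y$ to the diagonal blocks of $(I-\Pi_0)Y(I-\Pi_0)$ is then
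\[
(Y_j)_j\mapsto\big(\tfrac13Y_j+\tfrac19(Y_1+Y_2+Y_3)\big)_j.
\]
It is invertible and sends $\frac32I$ to $I$. By continuity, we can therefore fix \emph{distinct} $t_l$ in the upper half-plane, so close to $\omega$ that the following hold.
\begin{itemize}
\item There is $\Sigma=(I-\Pi)Y(I-\Pi)\succeq0$ whose diagonal blocks equal $I$. With $\Sigma_0=\frac32(I-\Pi_0)$,
\begin{align}
\|\Pi-\Pi_0\|_\op\le10^{-3},\qquad\|\Sigma-\Sigma_0\|_\op\le10^{-3}.\label{eq:close}
\end{align}
\item Every admissible $A$ has $\big|\|Z[A]\|^2-6N(A)\big|\le(u_1-u_0)n$. Here we use Lemma \ref{le:game}, part 1).
\end{itemize}
Consequently, parts 2) and 3) of Lemma \ref{le:game} hold for $\|Z[A]\|^2$ in place of $N(A)$, with the constants
\[
\bar u_0=5u_0+u_1<\bar u_1=u_0+5u_1.
\]
For small $\kappa$, the diagonal blocks of $\Omega$ are $\preceq\frac34I$ by \eqref{eq:close}. In the rest of the proof, $C$ does not depend on $\kappa$ or on the parameters $\eta$ and $r$ introduced below.

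\medskip
\emph{1) Converse Part:}~~Suppose that $\TM$ does not halt. We prove a crude bound that penalizes large eigenvalues and a sharp bound for operators with small eigenvalues, and then combine them.

\smallskip\noindent\emph{Evaluation of Large Eigenvalues:}

Let $m(Z)=\sum\min(h^2,1)$, summed over the eigenvalues $h$ of $Z$. We claim that, for small $\kappa$, every feasible $Z$ satisfies
\begin{align}
\Psi(Z)\le-\frac{m(Z)}{480}+C\kappa n.\label{eq:global}
\end{align}
Write $(I-Z)^{-1/2}=I+\Delta$, and let $\Delta^\pm$ be the positive and negative parts of $\Delta$. Summing over the eigenvalues $\delta$ of $\Delta$, we have
\begin{align}
\mathcal D:=\tr\big(Z(I+\Delta)^2\big)-\Psi(Z)
=\sum\big(\delta^2+2\delta-2\log(1+\delta)\big)\ge\|\Delta^+\|^2+2\|\Delta^-\|^2.
\end{align}
The matrix $(I+\Delta)\Sigma(I+\Delta)\succeq0$ has the same diagonal blocks as $(I+\Delta)^2$. Since $Z\preceq\Omega$ and $\Pi\Sigma=0$,
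\begin{align}
\Psi(Z)+\mathcal D\le\tr\big(\Omega(I+\Delta)\Sigma(I+\Delta)\big)
\le a\tr(\Pi\Delta\Sigma\Delta)+C\kappa(n+\|\Delta\|^2).\label{eq:g1}
\end{align}
In the rotated coordinates used for $\Pi_0$,
\[
\tr(\Pi_0\Delta\Sigma_0\Delta)=\tfrac12\|\Delta\|^2-\tfrac16\Big\|\sum_j\Delta_j\Big\|^2.
\]
Positive semidefinite matrices have nonnegative inner products, so
\[
\Big\|\sum_j\Delta_j\Big\|^2\ge\tfrac13\Big\|\sum_j\Delta_j^+\Big\|^2-\tfrac12\Big\|\sum_j\Delta_j^-\Big\|^2
\ge\tfrac13\|\Delta^+\|^2-\tfrac32\|\Delta^-\|^2.
\]
It follows that
\[
a\tr(\Pi_0\Delta\Sigma_0\Delta)\le a\big(\tfrac49\|\Delta^+\|^2+\tfrac34\|\Delta^-\|^2\big)\le\tfrac{14}{15}\mathcal D.
\]
By \eqref{eq:close}, replacing $\Pi_0,\Sigma_0$ with $\Pi,\Sigma$ adds at most $\|\Delta\|^2/60$. If $C\kappa\le1/60$, then \eqref{eq:g1} gives $\Psi(Z)\le-\|\Delta\|^2/30+C\kappa n$. Finally, $|(1-h)^{-1/2}-1|\ge\frac14\min(|h|,1)$, which proves \eqref{eq:global}.

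\smallskip\noindent\emph{Evaluation of Small Eigenvalues:}

Let $\eta$ be small and $\kappa\le\eta$. We claim that every feasible $Z$ with $\|Z\|_\op\le\eta$ satisfies
\begin{align}
\Psi(Z)+\eta\|Z\|^2\le\kappa^2(\theta\bar u_0+C\sqrt\eta)\,n.\label{eq:local}
\end{align}
We have $0\preceq\Omega-Z\preceq a\Pi+C_0\eta I$, where $C_0=1+\|\Omega_0\|_\op$. For any linear map $Y$ of the same shape as $\iota$, the trace of $(\iota+Y)^*(\Omega-Z)(\iota+Y)$ is nonnegative. Since $\Omega\iota=0$, this yields
\[
\tr Z\le-2\tr(Y^*Z\iota)+a\|\Pi Y\|^2+C_0\eta\|Y\|^2.
\]
Take $Y=\frac1a\Pi Z\iota+\frac1{C_0\eta}(I-\Pi)Z\iota$, and put $e=\|(I-\Pi)Z\iota\|$. Using $\|Z\iota\|=\|Z\|$ and $\Psi(Z)\le\tr Z+(\frac12+\eta)\|Z\|^2$, we obtain
\begin{align}
\Psi(Z)+\eta\|Z\|^2\le(\theta+C\eta)\|Z\|^2-\frac{e^2}{2C_0\eta}.\label{eq:l1}
\end{align}
If the right-hand side is negative, \eqref{eq:local} holds. We may therefore assume that
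\begin{align}
e\le C\sqrt\eta\,\|Z\|.\label{eq:l2}
\end{align}

We first show that $Z$ is close to some $Z[A]$. The map $x\mapsto x^j-T_jx^1$ vanishes on the range of $\Pi$, so $\|Z_j-T_jZ_1\|\le Ce$. As $Z_2$ is symmetric, $\|T_2Z_1-Z_1T_2^*\|\le Ce$. Write $Z_1=V\hat ZV^*$, where $V$ has columns $v_l$, and write the $(l,l')$ block of $\hat Z$ as $z\mapsto B_{ll'}z+\overline{A_{ll'}z}$. The same block of $V^{-1}(T_2Z_1-Z_1T_2^*)(V^*)^{-1}$ is
\[
z\mapsto(\overline{t_l}-t_{l'})B_{ll'}z+(\overline{t_l}-\overline{t_{l'}})\,\overline{A_{ll'}z}.
\]
The $t_l$ are distinct and lie in the upper half-plane. Hence every $B_{ll'}$, and every $A_{ll'}$ with $l\ne l'$, has norm at most $Ce$. The matrices $A_l:=A_{ll}$ are complex symmetric because $\hat Z$ is symmetric, and
\begin{align}
\|Z-Z[A]\|\le Ce.\label{eq:l3}
\end{align}

Next we show that $A/\kappa$ is close to an admissible tuple. Restrict $Z\preceq\Omega$ to $\ker\Pi$ and use a fixed right inverse of $x\mapsto\zeta(x)$. By \eqref{eq:kernel} and \eqref{eq:l3},
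\[
\re\sum_l\zeta_l^\T A_l\zeta_l\le\kappa f(\zeta)+\langle\zeta,\mathcal R\zeta\rangle
\]
for a symmetric $\mathcal R$ on $E\otimes\R^n$ with $\|\mathcal R\|\le Ce$. We have $\mathcal R\preceq|\mathcal R|\preceq2d\,I\otimes\tr_E|\mathcal R|$, where $\tr_E$ is the sum of the $2d$ diagonal $n\times n$ blocks. Since $f$ is positive definite, $\mathcal R\preceq f\otimes\mathcal F$ for a real $n\times n$ matrix $\mathcal F\succeq0$ with $\|\mathcal F\|\le Ce$. Define $\Xi\succeq0$ by $(I+\Xi)^2=I+\mathcal F/\kappa$. Substituting $(I+\Xi)^{-1}\zeta_l$ for $\zeta_l$ shows that
\[
A_l'=\kappa^{-1}(I+\Xi)^{-1}A_l(I+\Xi)^{-1}
\]
is admissible. Both $\|\Xi\|$ and $\|\Xi^2\|$ are at most $\|\mathcal F\|/\kappa$, and $\|A_l'\|_\op\le3$. By H\"older's inequality for Schatten norms,
\[
\|A_l-\kappa A_l'\|=\kappa\|\Xi A_l'+A_l'\Xi+\Xi A_l'\Xi\|\le9\|\mathcal F\|\le Ce.
\]
Therefore $\|Z\|\le\kappa\|Z[A']\|+Ce\le\kappa\sqrt{\bar u_0n}+Ce$. With \eqref{eq:l2} this gives $\|Z\|^2\le\kappa^2(\bar u_0+C\sqrt\eta)n$, and \eqref{eq:local} follows from \eqref{eq:l1}.

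We now fix $\eta\le1/960$ so small that the right-hand side of \eqref{eq:local} is at most $b_0n$, where
\begin{align}
b_0=\kappa^2\theta\,\frac{2\bar u_0+\bar u_1}{3},\qquad b_1=\kappa^2\theta\,\frac{\bar u_0+2\bar u_1}{3}.
\end{align}

\smallskip\noindent\emph{Splitting of the Spectrum:}

Fix an integer $r$ with $\xi:=1/r+36d^2/r^2\le\eta/32$, and let $\eta_i=\eta r^{-i}$. Let $Z$ be any feasible operator. For some $0\le i<r$, the eigenvalues with $\eta_{i+1}<|h|\le\eta_i$ contribute at most $m(Z)/r$ to $m(Z)$. Call an eigenvalue \emph{large} if $|h|>\eta_i$. Let $m_L$ be the contribution of the large eigenvalues to $m(Z)$, and let $Z_S$ be obtained from $Z$ by setting them to zero.

An eigenvector has $6d$ components in $\R^n$. Hence the eigenvectors of the large eigenvalues lie in $E^3\otimes\mathcal V$ for a subspace $\mathcal V\subseteq\R^n$ with
\[
\dim\mathcal V\le6d\,m_L/\eta_i^2.
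\]
If $P$ is the projection onto $E^3\otimes\mathcal V$, then
\begin{align}
\|Z_SP\|^2\le m(Z)/r+6d\,\eta_{i+1}^2\dim\mathcal V\le\xi\,m(Z).\label{eq:cross}
\end{align}
Let $Z'$ and $Z''$ be the compressions of $Z$ to $E^3\otimes\mathcal V$ and $E^3\otimes\mathcal V^\perp$. They are feasible at lengths $\dim\mathcal V$ and $n-\dim\mathcal V$, with $m(Z')\ge m_L$ and $\|Z''\|_\op\le\eta$. By \eqref{eq:cross},
\[
m(Z)=m_L+\|Z_S\|^2\le m_L+\|Z''\|^2+2\xi\,m(Z),
\]
so $m(Z)\le2(m_L+\|Z''\|^2)$. Also $\|Z-Z'\oplus Z''\|^2\le2\xi\,m(Z)$.

Along the segment from $Z'\oplus Z''$ to $Z$, the first derivative of $\Psi$ vanishes at the start. The second derivative is at most $16\|Z-Z'\oplus Z''\|^2$, because every operator on the segment is $\preceq\frac34I$. Using \eqref{eq:global} for $Z'$ and \eqref{eq:local} for $Z''$, we get
\begin{align}
\Psi(Z)&\le\Psi(Z')+\Psi(Z'')+32\xi\,(m_L+\|Z''\|^2)\nonumber\\
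&\le b_0n+\Big(-\frac1{480}+\eta+\frac{C\kappa}{\eta_r^2}\Big)m_L.
\end{align}
For sufficiently small $\kappa$ this is at most $b_0n$.

\medskip
\emph{2) Direct Part:}~~Suppose that $\TM$ halts. Let $A$ be given by Lemma \ref{le:game}, part 3), and put $Z^0=Z[A]$, so that $\|Z^0\|_\op\le C$. Decompose $x=\iota g+s+y$ orthogonally, with $y=\Pi x$. Here $g$ is the average of $x^1,x^2,x^3$. By \eqref{eq:kernel} and the slack $\beta|\zeta|^2$,
\[
\langle\iota g+s,Z^0(\iota g+s)\rangle\le\langle x,\Omega_0x\rangle-|s|^2/C.
\]
The last term absorbs the cross term between $s$ and $y$. Thus, for a constant $C_1$,
\[
\langle x,Z^0x\rangle\le\langle x,\Omega_0x\rangle+C_1|y|^2+2|y|\,|Z^0\iota g|.
\]
Multiplying by $\kappa$ and completing the square in $|y|$, we obtain
\[
\kappa\langle x,Z^0x\rangle\le\langle x,\Omega x\rangle+\frac{\kappa^2}{a-C_1\kappa}|Z^0\iota g|^2.
\]
With $\Lambda=\sum_j(Z_j^0)^2$, convexity gives $|Z^0\iota g|^2=\langle g,\Lambda g\rangle\le\frac13\sum_j\langle x^j,\Lambda x^j\rangle$. Hence the operator with blocks
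\begin{align}
Z_j=\kappa Z_j^0-\frac{\kappa^2}{3(a-C_1\kappa)}\Lambda
\end{align}
is feasible, and $\|Z\|_\op\le C\kappa$. Since $\tr Z^0=0$ and $\tr\Lambda=\|Z^0\|^2\ge\bar u_1n$,
\[
\Psi(Z)\ge\tr Z+\tfrac12\|Z\|^2-C\kappa^3n\ge\kappa^2\theta\bar u_1n-C\kappa^3n.
\]
For sufficiently small $\kappa$ we have $\|Z\|_\op\le\frac12$ and $\Psi(Z)\ge b_1n$. None of the requirements on $\kappa$ depends on $n$, so one computable $\kappa$ serves for both parts. \QED

\section{A Transport--Entropy Inequality on Finite Alphabets}\label{sec:test}

\subsection{Definitions}

Let $\mathcal A=\mathcal A_1\times\mathcal A_2\times\mathcal A_3$ be finite, and let $c,\lambda:\mathcal A\to\R$. For a triple $p$ of distributions on $\mathcal A_1^n,\mathcal A_2^n,\mathcal A_3^n$, define its \emph{excess} by
\begin{align}
F(p)=-\sum_jH(p_j)+\max_Q\E_Q\sum_{i=1}^nc(s_i)-\E_{\bar p}\sum_{i=1}^n\lambda(s_i).\label{eq:F}
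\end{align}
We call $p$ \emph{concentrated} if, under $\bar p$, the number $T(s)$ of occurrences of each letter $s\in\mathcal A$ satisfies
\begin{align}
\E\,e^{u(T(s)-\E T(s))}\le e^{2u^2n}\qquad(\forall u\in\R).\label{eq:conc}
\end{align}
A \emph{line in direction $j$} is a subset of $\mathcal A$ obtained by fixing the two coordinates other than the $j$th.

\subsection{Reduction from the Determinant Problem}

\begin{theorem}\label{th:test}
From $\TM$ one can compute $\mathcal A,c,\lambda$ and a rational $\gamma\in(0,1]$ with the following properties.
\begin{enumerate}
\item If $\TM$ does not halt, then $F(p)\ge0$ for every $n$ and $p$.
\item If $\TM$ halts, then $F(p)\le-\gamma n$ for some $n$ and some concentrated $p$.
\item The function $e^{-c}$ is rational, and $e^{-\lambda}=\rho_1+\rho_2+\rho_3$, where $\rho_j$ is nonnegative, rational, and constant on lines in direction $j$.
\item The sum of $e^{\lambda-c}$ over each line is less than $1$. \QED
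\end{enumerate}
\end{theorem}

The proof uses a special case of the Gaussian saturation theorem, due to Nakamura and Tsuji \cite{NT} for even functions and to Courtade and Wang \cite{CW} for centered ones. We write $h$ for differential entropy.

\begin{lemma}[\cite{NT,CW}]\label{le:gauss}
Let $M$ be a symmetric operator on a sum of three Euclidean spaces, with positive definite diagonal blocks. Among triples of centered distributions with finite second moments,
\begin{align}
\Phi(p)=\sum_jh(p_j)-\tfrac12\max_Q\E_Q\langle x,Mx\rangle
\end{align}
is maximized by a triple of nondegenerate Gaussians.
\end{lemma}
(\emph{Proof})~~For completeness, a proof is given in Appendix \ref{app:gauss}. \QED

\medskip\noindent
\emph{Proof of Theorem \ref{th:test}}

Take $\Omega,b_0,b_1$ from Theorem \ref{th:det} and a rational $0<\gamma\le\min\{1,(b_1-b_0)/20\}$. We say that a pair $(c,\lambda)$ has \emph{margin} $\gamma'$ if $F\ge\gamma'n$ for all triples when $\TM$ does not halt, and $F\le-\gamma'n$ for a designated triple when it halts. We start with margin $5\gamma$ and lose at most $\gamma$ four times.

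\smallskip\noindent\emph{Continuous Alphabets:}

Let $M=I-\Omega$, whose diagonal blocks are $\succeq\frac14I$. Let $M^\circ$ be $M$ with these blocks set to zero. On $E^3$ define
\[
c_0(x)=\tfrac12\langle x,Mx\rangle+3d\log(2\pi)+\tfrac14(b_0+b_1),\qquad
\varphi(x)=\tfrac12\langle x,M^\circ x\rangle,
\]
where $\pi$ is the circle constant. Let $F_0$ be \eqref{eq:F} for $(c_0,\varphi)$, with differential entropies. If $\bar p$ has mean $\mu$, centering $p$ decreases $F_0$ by $\frac12\langle\mu,(M-M^\circ)\mu\rangle\ge0$. For centered $p$,
\[
F_0(p)=-\Phi(p)+3dn\log(2\pi)+\tfrac14(b_0+b_1)n.
\]
For centered Gaussians with covariances $\Sigma_j\succ0$, semidefinite programming duality gives
\[
\max_Q\E_Q\langle x,Mx\rangle=\inf_{Z\text{ feasible}}\sum_j\tr\big((I-Z_j)\Sigma_j\big).
\]
For fixed $Z$, the resulting expression for $\Phi$ is largest at $\Sigma_j=(I-Z_j)^{-1}$, where it equals $3dn\log(2\pi)+\frac12\Psi(Z)$. By Lemma \ref{le:gauss} and Theorem \ref{th:det}, $(c_0,\varphi)$ has margin $(b_1-b_0)/4\ge5\gamma$. The designated triple is centered Gaussian, with covariances between $\frac23I$ and $2I$.

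\smallskip\noindent\emph{Quantization:}

For a large integer $\nu$, let $\mathcal G$ be the grid of mesh $\nu^{-2}$ in $[-\nu,\nu]^{2d}$. On $\mathcal G^3$ use the pair $(c_1,\varphi)$, where $c_1=c_0+12d\log\nu$, and call its excess $F_1$.

Given a triple on the grid, add independent uniform noise on $[-\frac12\nu^{-2},\frac12\nu^{-2}]$ to every real coordinate. The total differential entropy is the total discrete entropy minus $12dn\log\nu$. The functions $c_0$ and $\varphi$ change by at most $C/\nu$ per letter, and rounding maps couplings of the noisy triple to couplings of the original one. Hence $F_1$ is at least the value of $F_0$ on the noisy triple, minus $Cn/\nu$.

In the other direction, round each real coordinate $X_t$ of the designated Gaussian triple to the nearest grid point $[X_t]$. All variances are at most $2$, so $\E(X_t-[X_t])^2\le C\nu^{-4}$. Every coupling of the rounded triple lifts to a coupling of the Gaussian triple. By the Cauchy--Schwarz inequality, the last two terms of \eqref{eq:F}, evaluated with $(c_0,\varphi)$, therefore increase by at most $Cn/\nu$. For the vector $X$ of all $6dn$ coordinates,
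\[
h(X)\le H([X])+\sum_th(X_t\,|\,[X_t])\le H([X])-12dn\log\nu+Cn/\nu.
\]
Indeed, the conditional entropy in an interior cell is at most $-2\log\nu$. The two end cells have total probability at most $2e^{-(\nu-1)^2/4}$, and the conditional variance in each is at most $2$.

Thus $(c_1,\varphi)$ has margin $4\gamma$ for large $\nu$. We change $c_1$ by at most $\gamma$ to make $e^{-c_1}$ rational, which leaves margin $3\gamma$.

\smallskip\noindent\emph{Construction of $\lambda$:}

We have $\varphi=\varphi_{12}+\varphi_{13}+\varphi_{23}$, where $\varphi_{jj'}$ depends only on $(x^j,x^{j'})$. So $e^{-\varphi}$ is a product of functions of two coordinates, whereas property 3) requires a sum. We obtain a sum by attaching labels that select one of the three factors.

Let $\mathcal A_j=\mathcal G\times\mathbb F_2^r$, with letters $(x^j,\ell^j)$. Let $e_2,e_3\in\{0,1\}$ be the inner products $\ell^1\cdot\ell^2$ and $\ell^1\cdot\ell^3$ over $\mathbb F_2$. Put $c=c_1+3r\log2$ and
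\begin{align}
\rho_3=\Theta\,e_2\,e^{-2\varphi_{12}},\qquad\rho_2=e_3\,e^{-4\varphi_{13}},\qquad\rho_1=\Theta^{-2}e^{-4\varphi_{23}},
\end{align}
and define $\lambda=-\log(\rho_1+\rho_2+\rho_3)$. Let $\bar\lambda(x)$ be the average of $\lambda$ over the four values of $(e_2,e_3)$. As $\Theta\to\infty$, the term $\rho_3$ dominates in two of the four cases, and $\rho_2$ and $\rho_1$ dominate in one each. The powers of $\Theta$ cancel in the average, so $\bar\lambda\to\varphi$. Fix a large integer $\Theta$ and replace the three exponentials by close positive rationals, so that $|\bar\lambda-\varphi|\le\gamma$. Property 3) now holds, and $(c_1,\bar\lambda)$ has margin $2\gamma$. The values of $\lambda$ do not depend on $r$, so the sum in property 4) is at most $C2^{-2r}$.

It remains to compare $\lambda$ with $\bar\lambda$. We use the inner product as a two-source extractor \cite{CG}. Let the three labels be independent, with entropies $r\log2-D_j$. The labels at which the $j$th density, relative to the uniform distribution, exceeds $2^{r/4}$ have probability at most $6(D_j+1)/r$. The remaining part of each density has $L^2$ norm at most $2^{r/8}$. Consider any nontrivial character of $(e_2,e_3)$. After $\ell^3$ or $\ell^2$ is fixed, it is a Hadamard matrix in the other two labels. Its mean therefore has absolute value at most
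\[
2^{-r/2}\,2^{r/4}+\frac6r\sum_j(D_j+1).
\]
Expanding $\lambda-\bar\lambda$ in these three characters, we find that for large $r$ and each fixed $x$,
\begin{align}
|\E\lambda-\bar\lambda(x)|\le\gamma+D_1+D_2+D_3.\label{eq:label}
\end{align}
Fix such an $r$, large enough for property 4) as well.

For a triple $p$ on the alphabets $\mathcal A_j^n$, let $D_{ji}=r\log2-H(\ell_i^j|x_i^j)$. Then
\[
H(p_j)\le H(x_1^j,\dots,x_n^j)+nr\log2-\sum_iD_{ji}.
\]
Under $\bar p$, the three labels at position $i$ are independent given $x_i$, so \eqref{eq:label} applies at each position. Also, $c$ does not depend on the labels. Hence $F(p)$ is at least the excess of the grid marginals for $(c_1,\bar\lambda)$, minus $\gamma n$. This proves property 1). In the halting case, attach independent uniform labels to the rounded Gaussian triple. All $D_{ji}$ vanish, and \eqref{eq:label} gives $F(p)\le-\gamma n$.

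\smallskip\noindent\emph{Evaluation of Concentration:}

The Gaussian vector can be written as $X=X'+X''/\sqrt2$, where $X''$ is standard Gaussian and $X'$ is an independent Gaussian with covariance $\preceq2I$. Given $X'$, the $n$ labeled letters are independent. By Hoeffding's lemma, $T(s)-\E[T(s)|X']$ has conditional moment generating function at most $e^{u^2n/8}$. Moreover, $\E[T(s)|X']=\sum_i\psi(X_i')$, where $\psi$ is a $[0,1]$-valued function convolved with $\mathcal N(0,\frac12I)$ and is therefore $1$-Lipschitz. This sum is a $\sqrt{2n}$-Lipschitz function of a standard Gaussian vector. Its centered moment generating function is at most $e^{u^2n}$ by Gaussian concentration \cite[Theorem 5.5]{BLM}. The two bounds give \eqref{eq:conc}, and property 2) follows. \QED

\section{Construction of the Target Source}\label{sec:source}

The inequality $F\ge0$ places no constraint on the triple $p$, whereas a code must reproduce $\pi^n$ exactly. We bridge this gap by adding symbols that make $\lambda$ the marginal price of generating a letter. The idea of enlarging a problem so as to build in a Lagrange multiplier is familiar from Shor's work on additivity \cite{Shor}.

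\subsection{Definitions}

Take $\mathcal A,c,\lambda,\gamma$ from Theorem \ref{th:test}. For a line $\mathcal L$ in direction $j$, let $\rho(\mathcal L)$ be the value of $\rho_j$ on it. We discard the lines with $\rho(\mathcal L)=0$. Multiplying $e^{-c}$ and all the $\rho_j$ by one rational constant preserves the four properties, so we may assume that $\sum_{\mathcal L}\rho(\mathcal L)=1$.

For each line $\mathcal L$ in direction $j$, add a new symbol to the alphabet of terminal $j$. This symbol and the two fixed coordinates of $\mathcal L$ form a new letter $s_{\mathcal L}$. Let $\mathcal L^+=\mathcal L\cup\{s_{\mathcal L}\}$, and let $\mathcal S$ be the union of $\mathcal A$ and the new letters. Put $\sigma=e^{\lambda-c}$ on $\mathcal A$, and
\[
\sigma(s_{\mathcal L})=1-\sum_{s\in\mathcal L}\sigma(s),\qquad\lambda(s_{\mathcal L})=-\log\rho(\mathcal L).
\]
By property 4), $\sigma$ is a positive probability distribution on each $\mathcal L^+$. The target source is
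\begin{align}
\pi(s)=\sum_{\mathcal L:\,s\in\mathcal L^+}\rho(\mathcal L)\sigma(s)=\sigma(s)e^{-\lambda(s)}\qquad(s\in\mathcal S).
\end{align}
It is a rational probability distribution with support $\mathcal S$, and $\pi=e^{-c}$ on $\mathcal A$.

Extend $c$ to $\mathcal S$ as $-\log\pi$, and extend \eqref{eq:F} to all triples with $\bar p\ll\pi^n$. Let $R_0=\E_\pi[\lambda]$. Every decomposition of $\pi^n$ satisfies
\begin{align}
\E[J(p_W|\pi^n)]=nR_0+\E[F(p_W)].\label{eq:JF}
\end{align}

\subsection{Exact Resolvability of the Source}

Let $b=|\mathcal S|$ and $\pi_*=\min_{s\in\mathcal S}\pi(s)$, and put
\begin{align}
t=\frac{\gamma\pi_*}{16b},\qquad C_*=2b\exp\Big(b+\frac{8b^3}{\pi_*}\Big).
\end{align}

\begin{theorem}\label{th:source}
If $\TM$ does not halt, then $\Se(\pi)=R_0$. If $\TM$ halts, then
\begin{align}
\Se(\pi)\le R_0-\frac{\gamma t}{4C_*}.
\end{align}
\QED
\end{theorem}

\begin{remark}
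The length of the triple in property 2) has no computable bound. It is therefore essential that the saving in Theorem \ref{th:source} does not depend on this length. This is the purpose of \eqref{eq:conc}. \QED
\end{remark}

The following lemma shows that exchangeable distributions close to $\pi^n$ can be generated with little excess.

\begin{lemma}\label{le:exch}
Every exchangeable distribution $\nu$ on $\mathcal S^n$ has a decomposition with
\[
\E[F(p_W)]\le D(\nu\|\pi^n)+C\log(n+1).
\]
\end{lemma}
(\emph{Proof})~~Let $\mu(\mathcal L,s)=\rho(\mathcal L)\sigma(s)$ for $s\in\mathcal L^+$. Its second marginal is $\pi$. Draw $s^n$ from $\nu$, and then draw each $\mathcal L_i$ independently from $\mu(\cdot|s_i)$. Let $W$ consist of $\mathcal L^n$ and the joint type of $(\mathcal L^n,s^n)$.

Given $W$, the letters in the positions assigned to a line form a uniformly random arrangement of a fixed multiset, independently for different lines. Only the terminal in the direction of the line sees this arrangement. The terminals are thus conditionally independent, and $W$ defines a decomposition of $\nu$. At each position at most one terminal has a random output, so all couplings have the same single-letter marginals. Consequently
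\[
\E[F(p_W)]=-H(s^n|W)-\E\sum_i\log\sigma(s_i)
\le-H(s^n|\mathcal L^n)-\E\sum_i\log\sigma(s_i)+C\log(n+1).
\]
The first two terms on the right form the conditional divergence from $\mu^n$, given $\mathcal L^n$. This is at most the joint divergence from $\mu^n$, which equals $D(\nu\|\pi^n)$. \QED

\medskip\noindent
\emph{Proof of Theorem \ref{th:source}}

\emph{1) Converse Part:}~~Suppose that $\TM$ does not halt, and let $\bar p\ll\pi^n$. At each position $i$, the marginal $\bar p^{(i)}$ of $\bar p$ is supported on a product set inside $\mathcal S$. A new symbol determines the other two coordinates. Hence this product set is contained in $\mathcal A$ or in some $\mathcal L^+$.

Let $\mathcal I$ be the set of positions where it is contained in $\mathcal A$, and let $p^{\mathcal I}$ be the triple of marginals on $\mathcal I$. Every coupling of $p^{\mathcal I}$ extends to a coupling of $p$. At a position $i\notin\mathcal I$, every coupling has marginal $\bar p^{(i)}$. Subadditivity of entropy gives
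\begin{align}
F(p)\ge F(p^{\mathcal I})+\sum_{i\notin\mathcal I}\sum_s\bar p^{(i)}(s)\log\frac{\bar p^{(i)}(s)}{\sigma(s)}\ge0.
\end{align}
The last step uses property 1) and the fact that $\sigma$ sums to one on each $\mathcal L^+$. By \eqref{eq:JF} and Proposition \ref{pr:general}, $\Se(\pi)\ge R_0$. Equality follows from Lemma \ref{le:exch} with $\nu=\pi^n$.

\medskip
\emph{2) Direct Part:}~~Suppose that $\TM$ halts. Let $p$ be a concentrated triple of length $m$ with $F(p)\le-\gamma m$. We let $n\to\infty$ with $m$ fixed. Types are written as vectors of counts.

\smallskip\noindent\emph{Construction of the Code:}

Let $n_1$ be the largest multiple of $m$ not exceeding $tn$. Fill $n_1$ positions with independent copies of $\bar p$, and let $T_1$ be the resulting type. By \eqref{eq:conc},
\begin{align}
\Pr\{\|T_1-\E T_1\|_\infty\ge v\}\le2b\,e^{-v^2/(8tn)}\qquad(v\ge0).\label{eq:tail}
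\end{align}
Choose an integer vector with total $n-n_1$ that is within $1$ of $n\pi-\E T_1$ in each coordinate. Add independent uniform elements of $\{1,\dots,\lceil\sqrt n\rceil\}$ to its first $b-1$ coordinates, and subtract their sum from the last. Call the result $T_2$. It is independent of the first $n_1$ letters, and it is nonnegative for large $n$ because $t<\pi_*$. It satisfies
\begin{align}
\max_T\Pr\{T_2=T\}\le n^{-(b-1)/2},\qquad\|T_2+\E T_1-n\pi\|_\infty\le2b\sqrt n.\label{eq:T2}
\end{align}
Fill the remaining positions with a uniformly random sequence of type $T_2$, using the decomposition of Lemma \ref{le:exch}. Finally, apply a uniformly random permutation of all positions, which is made part of the seed. The output distribution $\nu_1$ is exchangeable.

\smallskip\noindent\emph{Evaluation of the Output Distribution:}

Let $T$ be a type of length $n$, and put $v=\|T-n\pi\|_\infty$. Stirling's bounds and $D\le\chi^2$ show that its type class has probability
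\begin{align}
\pi^n(T)\ge e^{-b}n^{-(b-1)/2}\exp\Big(-\frac{bv^2}{n\pi_*}\Big).\label{eq:stirling}
\end{align}
On the other hand, \eqref{eq:tail} and \eqref{eq:T2} give
\[
\nu_1(T)\le2b\,n^{-(b-1)/2}\exp\Big(-\frac{(v-2b\sqrt n)_+^2}{8tn}\Big).
\]
We have $v^2\le2(v-2b\sqrt n)_+^2+8b^2n$ and $1/(8t)\ge2b/\pi_*$. Hence $\nu_1(T)\le C_*\pi^n(T)$. Both distributions are uniform on type classes, so $\nu_1\le C_*\pi^n$ pointwise. We can therefore write
\begin{align}
\pi^n=\frac1{2C_*}\nu_1+\Big(1-\frac1{2C_*}\Big)\nu_2,\label{eq:mix}
\end{align}
where $\nu_2$ is an exchangeable distribution with $\nu_2\le2\pi^n$. By Lemma \ref{le:exch}, $\nu_2$ has a decomposition with mean excess $O(\log n)$.

\smallskip\noindent\emph{Evaluation of the Rate:}

The excess is additive over independent blocks and invariant under permutations of positions. The first $n_1$ positions contribute at most $-\gamma n_1$. For the others,
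\[
\|T_2-(n-n_1)\pi\|_\infty\le tn+2b\sqrt n.
\]
The divergence in Lemma \ref{le:exch} is at most the largest value of $-\log\pi^{n-n_1}(T_2)$. By \eqref{eq:stirling} at length $n-n_1\ge n/2$, this is at most $2bt^2n/\pi_*+o(n)$. Since $2bt/\pi_*\le\gamma/2$, the decomposition of $\nu_1$ has mean excess at most $-\gamma tn/2+o(n)$. From \eqref{eq:mix} and \eqref{eq:JF},
\[
\Gamma(\pi^n)\le nR_0-\frac{\gamma t}{4C_*}\,n+o(n),
\]
and Proposition \ref{pr:general} completes the proof. \QED

\medskip\noindent
\emph{Proof of Theorem \ref{th:main}}

The source $\pi$, the real number $R_0$, and the gap in Theorem \ref{th:source} are all computable from $\TM$. Compute an integer $N$ with $N\gamma t/(4C_*)\ge B+1$ and a rational $R$ with
\[
NR_0-B-1\le R\le NR_0-B.
\]
Output $\pi^N$ and $R$. Since $\Se(\pi^N)=N\Se(\pi)$, both inequalities of the theorem hold. An algorithm that approximated $\Se$ with error less than $B/2$ would decide the halting problem. \QED

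\section{Conclusions}

\begin{table}[t]
\caption{Distributed Resolvability of Finite-Alphabet Memoryless Sources}
\label{tab}
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c|c}
\hline
Requirement & Terminals & Characterization & Theorem \# \\ \hline\hline
Vanishing normalized divergence & $k\ge2$ & $C_{\rm W}(\pi)$ & Theorem \ref{th:wyner} (\cite{Wyner,LXC}) \\ \hline
Exact & $k=2$ & $\Gamma(\pi)$ & Theorem \ref{th:yu} (\cite{YT,Yu}) \\ \hline
Exact & $k\ge3$ & $\inf_n\Gamma(\pi^n)/n$, uncomputable & Theorem \ref{th:main} \\ \hline
\end{tabular}
\end{table}

We have shown that the exact variable-length resolvability of a memoryless source with three terminals cannot be computed, even approximately. Together with Yu's theorem, this determines for every number of terminals whether the general formula can be reduced to a single letter; see Table \ref{tab}. The obstruction lies in the converse. Proposition \ref{pr:general} gives computable upper bounds that converge to $\Se$, so no computable family of lower bounds can converge to it for all sources.

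The alphabets in our construction grow with the Turing machine, and the source has letters of probability zero. We have not determined whether $\Se$ is computable for three binary terminals, or for sources of full support. Our argument also relies on the terminals being free to use private randomness with memory. It does not decide the computability of exact resolvability through a single prescribed memoryless channel.

\appendices

\section{Proof of Proposition \ref{pr:general}}\label{app:general}

\noindent(i)~~We first prove the lower bounds. In a decomposition of $\pi^n$ we have $P_W(w)\bar p_w\le\pi^n$. Taking logarithms and averaging over any coupling of $p_w$ gives $J(p_w|\pi^n)\le-\log P_W(w)$. Hence $\Gamma(\pi^n)\le G(\pi^n)$. Also,
\[
H(U^{(L_n)})=\E[L_n]\log K+H(L_n),\qquad H(L_n)\le1+\log(1+\E[L_n]).
\]
Thus $\Se(\pi)\ge\limsup_nG(\pi^n)/n$.

\smallskip\noindent(ii)~~Discarding surplus letters shows that $\Se(\pi)\le\Se(\pi^m)/m$. It therefore remains to prove that $\Se(\pi)\le\Gamma(\pi)$ for every $\pi$.

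Fix a finite decomposition of $\pi$, put $J=\E[J(p_W|\pi)]$, and let $\varepsilon>0$ be small. Linear programming duality gives functions $f_{w,j}$ such that
\[
\log\frac{\bar p_w(x)}{\pi(x)}\le\sum_jf_{w,j}(x^j)\ \text{ on the support of }\bar p_w,\qquad
\sum_j\E_{p_{w,j}}[f_{w,j}]=J(p_w|\pi).
\]
Let $a_j=\E[f_{W,j}(X_j)]$. For a sequence $w^n$, restrict $\prod_ip_{w_i,j}$, without normalizing, to the set where $\sum_if_{w_i,j}(x_i^j)\le n(a_j+\varepsilon)$. Let $\tau_{w^n}$ be the product of these restrictions over $j$. For i.i.d.\ $W^n$,
\[
\tau_{W^n}\le e^{n(J+k\varepsilon)}\pi^n,\qquad\E[\tau_{W^n}]\le\pi^n,
\]
and the expected total mass of $\tau_{W^n}$ tends to one.

Average $M_n=\lceil e^{n(J+(k+1)\varepsilon)}\rceil$ independent copies of $\tau_{W^n}$. By the Chernoff bound, the average exceeds $(1+\varepsilon)\pi^n$ at a given point with probability at most $\exp(-\varepsilon^2e^{n\varepsilon}/3)$. For large $n$, some realization is therefore at most $(1+\varepsilon)\pi^n$ everywhere and has mass at least $1-\varepsilon$. Divide it by $1+\varepsilon$, and write the remainder of $\pi^n$ as a mixture of point masses. This gives a decomposition of $\pi^n$ whose seed distribution $P$ lives on a set $\mathcal W$ of size $e^{O(n)}$ and puts mass at least $1-2\varepsilon$ on $M_n$ points.

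We now generate $P$ from a variable-length uniform random number. Let $\ell$ be the least integer with $K^\ell\ge M_n/\varepsilon$. Then
\[
\sum_w\Big\lfloor\frac{K^\ell P(w)}{1-3\varepsilon}\Big\rfloor\ge(1+\varepsilon)K^\ell-M_n\ge K^\ell.
\]
So $P=(1-3\varepsilon)P_0+3\varepsilon P'$, where $P_0$ is an image of the uniform distribution on $\mathcal U^\ell$ and $P'$ is a distribution. Take $\ell'>\ell$ with $K^{\ell'}\ge|\mathcal W|$ and $\ell'=O(n)$. By the same rounding, for any $\ell''\ge\ell'$, every distribution on $\mathcal W$ is the average of an image of the uniform distribution on $\mathcal U^{\ell''}$ and another distribution. Apply this repeatedly to $P'$, with lengths $\ell',\ell'+1,\dots$. We obtain $P$ exactly, with $\E[L_n]\le\ell+3\varepsilon(\ell'+1)$. Letting $\varepsilon\downarrow0$ gives $\Se(\pi)\le J$, which proves the proposition.

\smallskip
Using $P_0$ alone gives a fixed-length code with output distribution at most $\pi^n/(1-3\varepsilon)$. Conversely, a fixed-length code with output distribution at most $(1+o(1))\pi^n$ can be completed by point masses to a decomposition of $\pi^n$, at an entropy cost of $o(n)$. This proves the statement about the R\'enyi divergence in Sec.\ \ref{sec:main}.

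\section{Proof of Lemma \ref{le:game}}\label{app:game}

Let $\varepsilon=1/(4d^2)$. The matrix with entries $(\delta_{ll'}+\varepsilon g_{ll'})^{1/2}$ is strictly diagonally dominant, so it is the Gram matrix of a basis $v_1,\dots,v_d$. Writing $A_l=X_l+iY_l$ with $X_l,Y_l$ real symmetric, we have
\begin{align}
N(A)=\sum_l\tr(X_l^2+Y_l^2)+\varepsilon\sum_{l,l'}g_{ll'}\tr(X_lX_{l'}+Y_lY_{l'}).\label{eq:N}
\end{align}
For $\zeta=s+iy$, let $\bar s_{\mathcal J}$ be the mean of $s_l$ over a class $\mathcal J$. With $0<\beta\le1/(10d)$, define
\[
f(\zeta)=\beta|\zeta|^2+\sum_{\mathcal J}\Big((1+\beta)|\bar s_{\mathcal J}|^2+(1+\beta^{-1})\sum_{l\in\mathcal J}|s_l-\bar s_{\mathcal J}|^2\Big).
\]

\noindent(i)~~If $\TM$ halts, let $A_l=X_l$ be the projections of Theorem \ref{th:mip}. Then $N(A)=(q+\varepsilon)n$, and for each class,
\[
\re\sum_{l\in\mathcal J}\zeta_l^\T X_l\zeta_l\le\sum_{l\in\mathcal J}s_l^\T X_ls_l
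=\Big|\bar s_{\mathcal J}+\sum_{l\in\mathcal J}X_l(s_l-\bar s_{\mathcal J})\Big|^2.
\]
This is at most the term of $f$ belonging to $\mathcal J$. So part 3) holds with $u_1=q+\varepsilon$.

\smallskip\noindent(ii)~~Let $A$ be admissible, and now write $A_l'=(A_l+\beta I)/(1+3d\beta)=X_l+iY_l$. In \eqref{eq:adm}, take $\zeta_l=s+iy_l$ on one class $\mathcal J$ and $\zeta_l=0$ elsewhere. This gives
\begin{align}
\sum_{l\in\mathcal J}\big(s^\T X_ls-y_l^\T X_ly_l-2s^\T Y_ly_l\big)\le|s|^2\qquad(\forall s,y_l\in\R^n).
\end{align}
Thus $X_l\succeq0$ and $\sum_{l\in\mathcal J}X_l\preceq I$. Now take $y_l=-(2I-X_l)Y_ls$, and use $2(2-x)-x(2-x)^2\ge2-x$ on $[0,1]$. We obtain
\begin{align}
\sum_{l\in\mathcal J}\big(X_l+Y_l(2I-X_l)Y_l\big)\preceq I.\label{eq:povm}
\end{align}
In particular, $Y_l^2\preceq I-X_l$. So $\|A_l'\|_\op\le2$ and $\|A_l-A_l'\|_\op\le7d\beta$, which proves part 1). We also have $\tr(X_lY_l^2)\le\tr(X_l-X_l^2)$, so the trace of \eqref{eq:povm} yields
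\[
\sum_{l\in\mathcal J}\tr(X_l^2+2Y_l^2)\le n.
\]
The terms $\varepsilon g_{ll'}\tr(Y_lY_{l'})$ in \eqref{eq:N} sum to at most $\sum_l\tr Y_l^2$. Hence
\[
N(A')\le qn+\varepsilon\sum_{l,l'}g_{ll'}\tr(X_lX_{l'}).
\]
Completing the $X_l$ to a measurement family can only increase the last sum. If $\TM$ does not halt, we conclude that $N(A)\le(q+\varepsilon/2+C\beta)n$, where $C$ does not depend on $\beta$. For small $\beta$, part 2) holds with $u_0=q+3\varepsilon/4$.

\section{Proof of Lemma \ref{le:gauss}}\label{app:gauss}

We use the doubling argument; cf.\ \cite{CW}. Let $M_{jj}$ be the diagonal blocks of $M$, and let $M^\circ$ be its off-diagonal part. Up to an additive constant,
\[
\Phi(p)=-\sum_jD\big(p_j\|\mathcal N(0,M_{jj}^{-1})\big)-\tfrac12\mathcal T(p),\qquad
\mathcal T(p)=\max_Q\E_Q\langle x,M^\circ x\rangle.
\]

\noindent(i)~~We first show that a maximizer exists. The independent coupling gives $\mathcal T(p)\ge0$ for centered $p$. So $\Phi$ is bounded above, and a maximizing sequence has bounded divergences and hence bounded second moments. A subsequence converges weakly to a centered triple. It suffices to show that $\Phi$ is upper semicontinuous along weakly convergent sequences $p^{(m)}\to p$ with bounded second moments.

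The divergences are lower semicontinuous. For $\mathcal T$, fix an optimal coupling $Q$ of $p$. Partition the $j$th space into finitely many $p_j$-continuity sets of positive probability. The probabilities and conditional means of the cells under $p_j^{(m)}$ converge to those under $p_j$. Couple $p^{(m)}$ by first drawing three cells from a joint distribution that converges to the one under $Q$, and then drawing independently within the cells. This shows that
\[
\liminf_m\mathcal T(p^{(m)})\ge\E_Q\langle\tilde x,M^\circ\tilde x\rangle,
\]
where $\tilde x^j$ is the conditional mean of $x^j$ given its cell. Refining the partitions makes $\tilde x\to x$ in $L^2$, so $\mathcal T$ is lower semicontinuous.

\smallskip\noindent(ii)~~Let $p$ be a maximizer, with value $\Phi^*$. For independent $X_j,X_j'\sim p_j$, put
\[
U_j=\frac{X_j+X_j'}{\sqrt2},\qquad V_j=\frac{X_j-X_j'}{\sqrt2}.
\]
Then $2h(p_j)=h(U_j)+h(V_j|U_j)$. The distribution of $V_j$ given $U_j$ is symmetric, hence centered. Couple $U_1,U_2,U_3$ optimally, and then couple the three conditional distributions of the $V_j$ optimally. Rotating back gives two couplings $X,X'$ of $p$, with
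\[
\langle U,MU\rangle+\langle V,MV\rangle=\langle X,MX\rangle+\langle X',MX'\rangle.
\]
Consequently
\[
2\Phi^*\le\Phi(p_U)+\E[\Phi(p_{V|U})]\le\Phi(p_U)+\Phi^*,
\]
so $p_U$ is also a maximizer. Iterating, we obtain maximizers that converge weakly to a Gaussian triple by the central limit theorem. By (i) the limit is a maximizer, and it is nondegenerate because $\Phi^*$ is finite.

\end{document}
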